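\documentclass{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\sgn}{\operatorname{sgn}}

\title{The High-Temperature Phase of a\\ Driven Ising Lattice Gas with Long Jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Ising lattice gas on $\Z^d$ driven by a constant field. For $d\ge2$ its stationary states are not explicit, and it is a long-standing problem to show that at high temperature there is exactly one ergodic stationary state for each density. We prove this for jump kernels of order $|z|^{-d-\alpha}$ with $0<\alpha<d$, for every finite-range interaction and every finite field. In particular, the gas does not separate into phases. Product measures converge to the stationary states at an algebraic rate. For $1<\alpha<d$ we derive the Euler hydrodynamic limit for all times, including those after the formation of shocks. The uniqueness part also holds for exponentially decaying kernels and for the original nearest-neighbour model with repulsive interaction. The ferromagnetic model with only nearest-neighbour jumps is not covered.
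\end{abstract}

\section{Introduction}
The driven lattice gas goes back to Katz, Lebowitz and Spohn \cite{KLS}, who proposed it as a model for charge transport in ionic conductors. It is the Markov process $\eta_t$ on $X=\{0,1\}^{\Z^d}$ with generator
\begin{equation}\label{model}
Lf(\eta)=\sum_{a\ne b}\eta(a)(1-\eta(b))\,c(a,b,\eta)\,\big[f(\eta^{a\to b})-f(\eta)\big]
\end{equation}
and rates
\begin{equation}\label{rates}
c(a,b,\eta)=p(b-a)\,\Phi\big(\beta\Delta(a,b,\eta)-\cE\cdot(b-a)\big),\qquad
\Delta(a,b,\eta)=H(\eta^{a\to b})-H(\eta^{b\to a}).
\end{equation}
Here $\eta^{a\to b}$ has a hole at $a$ and a particle at $b$, and agrees with $\eta$ elsewhere. The parameter $\beta\ge0$ is the inverse temperature, and $\cE\in\R^d$ is the field in units of the temperature. The jump kernel $p\ge0$ is even and summable, with $p(0)=0$. The function $\Phi:\R\to(0,1]$ is nonincreasing and satisfies the local detailed balance relation $\Phi(s)=e^{-s}\Phi(-s)$. Examples are $\min\{1,e^{-s}\}$ and $(1+e^s)^{-1}$. The energy $H$ is the formal sum of all translates of a local function. We think mainly of the Ising energies
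\[
H(\eta)=\mp\sum_{\{x,y\}:\,|x-y|=1}\eta(x)\eta(y),
\]
where the upper sign is ferromagnetic and the lower sign is repulsive. In all cases there are $R\ge1$ and $h_0\ge0$ such that $|\Delta|\le h_0$ and $\Delta(a,b,\cdot)$ depends only on the sites in
\[
V(a,b)=\{y\notin\{a,b\}:\ |y-a|\le R\ \text{or}\ |y-b|\le R\}.
\]

For $\cE=0$ the Gibbs measures of $H$ are reversible. For $\cE\neq0$ and $d\ge2$ there is in general no formula for the stationary measures. The accepted picture for small $\beta$ is the following (see \cite{ELS,SZ,Spohn}).
\begin{itemize}
\item[(a)] For every $\rho\in[0,1]$ there is exactly one stationary measure $\mu_\rho$ which is ergodic under translations and has density $\rho$.
\item[(b)] Under the hyperbolic scaling of space and time, the density converges to the entropy solution of
\begin{equation}\label{claw}
\partial_tu+\operatorname{div}j(u)=0\ \text{ in }(0,\infty)\times\R^d,\qquad u(0,\cdot)=u_0,
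\end{equation}
where $j(\rho)$ is the mean current under $\mu_\rho$.
\end{itemize}
Compactness does not give the existence part of (a). It produces a translation invariant stationary measure with mean density $\rho$, but this could be a mixture of a dilute and a dense phase. That is what one expects for the ferromagnet at low temperature.

For $\beta=0$ the process is a simple exclusion process and the Bernoulli product measures are stationary. In this case (a) is due to Liggett \cite{Lig76}, and (b) to Rezakhanlou \cite{Rez} for finite-range $p$. Simulations and formal expansions indicate that for $\beta>0$ the stationary correlations decay only like a power of the distance, however high the temperature \cite{LT,ZWLV}. To our knowledge, (a) and (b) have not been proved for the driven Ising gas \eqref{rates} in any dimension $d\ge2$.

The purpose of this paper is to prove (a) and (b) when the particles can make long jumps. We distinguish three settings.
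\begin{itemize}
\item[(H0)] $p$ is the indicator function of $\{|z|=1\}$ and $H$ is the repulsive Ising energy.
\item[(H1)] $H$ is arbitrary, and there is a $\kappa$ such that $0<p(z)\le\kappa\,p(z')$ for all $z,z'\ne0$ with $|z-z'|\le R$.
\item[(H2)] (H1) holds, and $p(z)\ge\kappa^{-1}|z|^{-d-\alpha}$ for some $\alpha\in(0,d)$ and all $z\ne0$.
\end{itemize}
Exponentially decaying kernels satisfy (H1). Condition (H2) holds for the nearest-neighbour kernel plus any positive multiple of $|z|^{-d-\alpha}$. It allows kernels with finite first moment if $d\ge2$, and with finite variance if $d\ge3$.

In Section \ref{sec:coupled} we show that in all three settings the dynamics is an $L^1$-contraction at high temperature. This gives the uniqueness part of (a), see Theorem \ref{thm:unique}. Our main results concern (H2) and are found in Section \ref{sec:long}. Theorem \ref{thm:twoblock} compares the densities in blocks of side $\ell$ and $2\ell$, with an error that is summable over dyadic scales. The idea is that long jumps smooth out a structure of size $\ell$ in a time of order $\ell^\alpha$, while the noise needs a time of order at least $\ell^d$ to create one. Statements (a) and (b) then follow as Theorems \ref{thm:main} and \ref{thm:euler}. We do not prove existence at every density under (H0) or (H1) alone. The method does not apply to the ferromagnet with only nearest-neighbour jumps, see Remark \ref{rem:ferro}.
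\bigskip

Let us review the related work on attractive, that is order-preserving, particle systems. Liggett \cite{Lig77} found sufficient conditions and a coupling for Spitzer's exclusion processes with speed change. The closest work to Section \ref{sec:coupled} is that of Gobron and Saada \cite{GS}. They characterize attractiveness for general exclusion rates, and our coupling uses their device of pairing jumps with a common departure or arrival site. They also show that the extremal translation invariant stationary measures of an irreducible attractive process are indexed by a closed set of densities. That set is left undetermined unless the stationary measures are explicit, and the same is true in \cite{BGRS}. Theorem \ref{thm:main} shows that here it is all of $[0,1]$.

Euler limits without explicit stationary measures were obtained for $d=1$ in \cite{BGRS,Sep}. The multidimensional results in \cite{Rez} and, for long jumps, in \cite{SS} concern systems with product stationary measures. Our proof of (b) follows the entropy method of \cite{Rez}, with Theorem \ref{thm:main} in place of the product structure. A variance bound related to Lemma \ref{lem:var} appears for monotone surface growth in \cite{Cha}.
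\bigskip

\noindent\textbf{Notations.}
We write $|\cdot|$ for the $\ell^1$-norm and put $(\tau_z\eta)(x)=\eta(x+z)$. The configuration $\eta^{y,i}$ is $\eta$ with the value at $y$ set to $i$. Block densities and the empirical density are
\[
\eta^\ell=\ell^{-d}\sum_{x\in\Lambda_\ell}\eta(x),\qquad \Lambda_\ell=\{0,\dots,\ell-1\}^d,\qquad \varrho(\eta)=\limsup_{\ell\to\infty}\eta^\ell .
\]
A probability measure is \emph{homogeneous} if it is translation invariant, and \emph{ergodic} if it is homogeneous and ergodic under translations. The Bernoulli product measure with density $\rho$ is $\nu_\rho$. The space $\cD$ consists of the continuous functions with
\[
\tn f:=\sum_y\sup_\eta|f(\eta^{y,1})-f(\eta^{y,0})|<\infty .
\]
The letter $C$ stands for constants that depend only on $d$, $p$, $H$, $\Phi$, the parameters in (H1) and (H2), an upper bound for $|\cE|$, and any test function under consideration.

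We use the following facts from \cite[Chapter I, Sections 3 and 4]{Lig85}. Consider a translation invariant particle system with finitely many states per site. Suppose that the sum of $\sup c+\tn c$ over the rates $c$ of all transitions that change the origin is finite. Then the rates define a Feller semigroup $P_t$. The space $\cD$ lies in the domain of the generator and is preserved by $P_t$, and the local functions form a core. If $\nu$ is ergodic, then so is $\nu P_t$. All of this applies to \eqref{model}.

\section{The conservation law and the coupled lattice gas}\label{sec:coupled}
This section collects the $L^1$-theory for the macroscopic and the microscopic problem. Condition (H2) is not needed here.

\subsection{The conservation law}
Let $j:[0,1]\to\R^d$ be Lipschitz continuous and let $u_0:\R^d\to[0,1]$ be measurable. Put $q(\rho,\lambda)=\sgn(\rho-\lambda)(j(\rho)-j(\lambda))$. A measurable family $Y_{t,v}({\rm d}\rho)$ of probability measures on $[0,1]$ is a \emph{measure-valued entropy solution} of \eqref{claw} if
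\begin{equation}\label{entropy}
\int_0^\infty\!\!\int_{\R^d}\Big(\langle Y_{t,v},|\rho-\lambda|\rangle\,\partial_t\psi+\langle Y_{t,v},q(\rho,\lambda)\rangle\cdot\nabla\psi\Big)\dd v\dd t+\int_{\R^d}|u_0-\lambda|\,\psi(0,\cdot)\dd v\ge0
\end{equation}
for all $\lambda\in[0,1]$ and all nonnegative $\psi\in C_c^\infty([0,\infty)\times\R^d)$. If $Y_{t,v}=\delta_{u(t,v)}$, then $u$ is an entropy solution in the sense of Kruzhkov \cite{Kru}. The choices $\lambda=0,1$ show that $u$ is a weak solution, and we always take its version that is weakly continuous in $t$.

\begin{theorem}[DiPerna \cite{DiP}]\label{thm:diperna}
Up to null sets there is at most one measure-valued entropy solution of \eqref{claw}, and it has the form $Y_{t,v}=\delta_{u(t,v)}$.
\end{theorem}
\begin{proof}
The result is usually stated for smooth flux. We recall the argument for Lipschitz flux in Appendix \ref{app}.
\end{proof}

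\subsection{The coupled lattice gas}
For $(\eta,\xi)\in X^2$ we define the indicators of positive and negative \emph{discrepancies} by
\[
\chi_x^+=\xi(x)(1-\eta(x)),\qquad \chi_x^-=\eta(x)(1-\xi(x)),\qquad \chi_x=\chi_x^++\chi_x^- .
\]
If two copies of the process merely jump together as often as possible, then the interaction creates new discrepancies. At high temperature this can be avoided.

\begin{lemma}[Coupling]\label{lem:coupling}
Assume {\rm(H0)} or {\rm(H1)}. There are constants $\beta_0\in(0,1]$ and $\gamma>0$, with the same dependence as $C$, such that for $0\le\beta\le\beta_0$ the following holds. There is a translation invariant Feller process $(\eta_t,\xi_t)$ on $X^2$, with generator $\bar L$, whose components both evolve by \eqref{model} and which has these properties.
\begin{itemize}
\item[(i)] There are a summable $B:\Z^d\to[0,\infty)$ and continuous, translation covariant functions $m^\pm(x,y)$ and $A^\pm_x$ on $X^2$ such that
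\begin{equation}\label{balance}
\bar L\chi^\pm_x=\sum_y\big(m^\pm(y,x)-m^\pm(x,y)\big)-A^\pm_x,
\end{equation}
\begin{equation}\label{mA}
0\le m^\pm(x,y)\le B(y-x)\chi_x^\pm,\qquad A_x^\pm\ge\gamma\sum_yp(y-x)\chi^\pm_x\chi^\mp_y .
\end{equation}
\item[(ii)] If $|x-y|=1$, $\chi_x^+=1$ and $\chi_y=0$, then at rate at least $\gamma$ the discrepancy moves from $x$ to $y$ and no other site changes.
\item[(iii)] Let $\sum_z|z|p(z)<\infty$. Then $\sum_z|z|B(z)<\infty$. Define the currents
\[
J(\eta)=\sum_zz\,\eta(0)(1-\eta(z))c(0,z,\eta),\qquad Q=\sum_zz\,\big(m^+(0,z)+m^-(0,z)\big).
\]
If $M$ is a homogeneous measure on $X^2$ with $M(\eta\le\xi)=1$, then $\int Q\dd M=\int(J(\xi)-J(\eta))\dd M$. If $M(\xi\le\eta)=1$, then $\int Q\dd M=\int(J(\eta)-J(\xi))\dd M$.
\end{itemize}
\end{lemma}
\begin{proof}
The construction is given in Appendix \ref{app}.
\end{proof}

From now on $\beta_0$ is the constant from Lemma \ref{lem:coupling}, and pairs of processes are always coupled in this way.

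\begin{corollary}[$L^1$-contraction]\label{cor:contraction}
Assume {\rm(H0)} or {\rm(H1)}, and let $\beta\le\beta_0$.
\begin{itemize}
\item[(i)] If the law of $(\eta_0,\xi_0)$ is homogeneous, then $D(t):=\E\chi_0(t)$ is nonincreasing and
\begin{equation}\label{dissipation}
\int_0^\infty\sum_zp(z)\,\E\big[\chi_0^+(t)\chi^-_z(t)\big]\dd t\le\gamma^{-1}.
\end{equation}
\item[(ii)] The response $k_t(y,x,\eta):=\E_{\eta^{y,1}}\eta_t(x)-\E_{\eta^{y,0}}\eta_t(x)$ to an additional particle satisfies
\begin{equation}\label{kernel}
k_t(y,x,\eta)\ge0,\qquad\sum_xk_t(y,x,\eta)\le1 .
\end{equation}
\end{itemize}
\end{corollary}
\begin{proof}
By homogeneity the sum in \eqref{balance} has mean zero. Hence $D'=-\E(A_0^++A_0^-)$, and (i) follows from \eqref{mA}.

For (ii) start the coupling from $(\eta^{y,0},\eta^{y,1})$ and put $w^\pm_x(t)=\E\chi_x^\pm(t)\in[0,1]$. By \eqref{balance} and \eqref{mA} we have $\partial_tw^\pm\le B*w^\pm$. Iteration gives $w^\pm(t)\le\sum_n\frac{t^n}{n!}B^{*n}*w^\pm(0)$. Thus $w^-=0$, and $w^+(t)$ is summable, locally uniformly in $t$. We may therefore sum \eqref{balance} over $x$ and obtain $\sum_xw_x^+(t)\le1$. Finally, $k_t(y,x,\eta)=w_x^+(t)-w^-_x(t)$.
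\end{proof}

The next two statements follow Liggett's scheme \cite{Lig76}, see also \cite{GS}.

\begin{lemma}[Ordering]\label{lem:order}
Assume {\rm(H0)} or {\rm(H1)}, and let $\beta\le\beta_0$. Let $M$ be homogeneous and stationary for $\bar L$. Then, $M$-almost surely, $\varrho(\eta)\le\varrho(\xi)$ implies $\eta\le\xi$, and $\varrho(\xi)\le\varrho(\eta)$ implies $\xi\le\eta$.
\end{lemma}
\begin{proof}
We claim that $\chi_x^+\chi_y^-=0$ almost surely for all $x,y$. By \eqref{dissipation} this holds if $p(y-x)>0$, which settles the case (H1).

Under (H0), suppose that the claim holds for distances up to $n\ge1$. Let $|x-y|=n+1$ and let $x'$ be a neighbour of $x$ with $|x'-y|=n$. The function $f=\chi_{x'}^+\chi_y^-$ vanishes almost surely, and $\chi_{x'}=0$ almost surely on $\{\chi_x^+\chi_y^-=1\}$. Lemma \ref{lem:coupling}(ii) gives $\bar Lf\ge\gamma\chi_x^+\chi_y^-$ almost surely. Since $\int\bar Lf\dd M=0$, the claim follows.

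So $\eta\le\xi$ or $\xi\le\eta$ almost surely. On the translation invariant event $\{\varrho(\eta)=\varrho(\xi)\}$ the discrepancies then have spatial density zero. By the ergodic theorem $\eta=\xi$ almost surely on that event.
\end{proof}

\begin{theorem}[Uniqueness of stationary states]\label{thm:unique}
Assume {\rm(H0)} or {\rm(H1)}, and let $\beta\le\beta_0$. For every $\rho\in[0,1]$ there is at most one homogeneous stationary measure $\mu_\rho$ with $\mu_\rho(\varrho=\rho)=1$. These measures are ergodic, and every homogeneous stationary measure is a mixture of them. If $\mu_\rho$ and $\mu_{\rho'}$ exist and $\rho\le\rho'$, then they have a homogeneous coupling with $\eta\le\xi$.
\end{theorem}
\begin{proof}
Let $\mu$ and $\mu'$ be homogeneous and stationary, with almost sure densities $\rho\le\rho'$. Start the coupling from $\mu\otimes\mu'$ and take a limit point of the time averages of its law. This limit is homogeneous and stationary and has marginals $\mu$ and $\mu'$. By Lemma \ref{lem:order} it is carried by $\{\eta\le\xi\}$, and by $\{\eta=\xi\}$ if $\rho=\rho'$. This proves the ordering and the uniqueness. As $D$ is monotone, it also shows that $D(t)\to0$ for the initial law $\mu_\rho\otimes\mu_\rho$.

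Let $\mu_\rho=\int\nu\,\pi({\rm d}\nu)$ be the ergodic decomposition. The measures $\nu P_t$ are ergodic and average to $\mu_\rho$. By uniqueness of the decomposition they are again distributed according to $\pi$. For local $f$ we couple from $\nu\otimes\nu'$ and integrate, which gives
\[
\iint|\nu(f)-\nu'(f)|\dd\pi\dd\pi=\iint|\nu P_t(f)-\nu'P_t(f)|\dd\pi\dd\pi\le\tn f\,D(t)\to0 .
\]
Hence $\pi$ is a point mass and $\mu_\rho$ is ergodic.

If $\nu$ is ergodic, then $\nu P_t$ is ergodic with the same mean density. Therefore $\varrho(\eta_t)=\varrho(\eta_0)$ almost surely for every homogeneous initial law. If $\mu$ is homogeneous and stationary, it follows that $\int g(\varrho)\,Lf\dd\mu=0$ for all bounded measurable $g$ and all local $f$. So almost all conditional measures $\mu(\,\cdot\,|\,\varrho=\rho)$ are stationary. They are also homogeneous, and hence equal to $\mu_\rho$.
\end{proof}

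\begin{remark}\label{rem:ferro}
Lemma \ref{lem:coupling} is false for the Ising ferromagnet with nearest-neighbour jumps, $\Phi(s)=(1+e^s)^{-1}$ and any $\beta>0$. Let $e$ be a lattice unit vector. A single particle at $0$ fills the site $e$ at rate $\Phi(-\cE\cdot e)$. A second particle at $-e$ lowers this rate to $\Phi(\beta-\cE\cdot e)$, which contradicts \eqref{kernel} for small $t$. Under (H1) the direct jump from $-e$ to $e$ compensates for this loss.
\end{remark}

\section{The lattice gas with long jumps}\label{sec:long}
Throughout this section we assume (H2) and $0\le\beta\le\beta_0$.

\subsection{Preliminaries on block densities}
The first lemma says that a block density is essentially determined by the initial configuration, as long as the time is small compared with the volume of the block.

\begin{lemma}[Variance of block densities]\label{lem:var}
If the law of $\eta_0$ is homogeneous, then
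\begin{equation}\label{condvar}
\E\operatorname{Var}\big(\eta_t^\ell\,\big|\,\eta_0\big)\le Ct\,\ell^{-d}\qquad(t\ge0,\ \ell\ge1).
\end{equation}
If $\eta_0$ has law $\nu_\rho$, then $\E(\eta_t^\ell-\rho)^2\le C(1+t)\ell^{-d}$.
\end{lemma}
\begin{proof}
Put $G_s(\eta)=\E_\eta\eta_s^\ell$, so that $G_s$ and $G_s^2$ belong to $\cD$. By \eqref{kernel},
\[
g_s(y,\eta):=G_s(\eta^{y,1})-G_s(\eta^{y,0})=\ell^{-d}\sum_{x\in\Lambda_\ell}k_s(y,x,\eta)\in[0,\ell^{-d}].
\]
For a fixed $\eta$, \eqref{kernel} does not control the sum of $g_s(y,\eta)$ over $y$. It does so on average. If $\nu$ is homogeneous and $x,z\in\Z^d$, translation by $y$ gives
\[
\sum_y\int k_s(y,x,\eta^{y-z,0})\dd\nu=\int\sum_yk_s(0,x-y,\eta^{-z,0})\dd\nu\le1 .
\]
Averaging over $x\in\Lambda_\ell$ we get
\begin{equation}\label{transport}
\sum_y\int g_s(y,\eta^{y-z,0})\dd\nu\le1 .
\end{equation}
For $z=0$ the integrand is $g_s(y,\eta)$.

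If $\eta(a)=1$ and $\eta(b)=0$, then $G_s(\eta^{a\to b})-G_s(\eta)=g_s(b,\eta^{a,0})-g_s(a,\eta)$. Since $c(a,b,\eta)\le p(b-a)$, the function $\Gamma_s:=L(G_s^2)-2G_sLG_s$ satisfies
\[
\Gamma_s(\eta)\le\ell^{-d}\sum_{a\neq b}p(b-a)\big(g_s(b,\eta^{a,0})+g_s(a,\eta)\big).
\]
By \eqref{transport} we have $\int\Gamma_s\dd\nu\le2\ell^{-d}\sum_zp(z)$ for every homogeneous $\nu$. Differentiation of $s\mapsto P_s(G_{t-s}^2)$ shows that the left side of \eqref{condvar} equals $\int_0^t\E\,\Gamma_{t-s}(\eta_s)\dd s$. This proves \eqref{condvar}.

For the initial law $\nu_\rho$ we have $\E\eta^\ell_t=\rho$. The Efron--Stein inequality and \eqref{transport} give
\[
\operatorname{Var}_{\nu_\rho}(G_t)\le\sum_y\int g_t(y,\eta)^2\dd\nu_\rho\le\ell^{-d}.
\]
Adding this to \eqref{condvar} yields the second claim.
\end{proof}

The second lemma turns closeness of block densities into closeness site by site. It is the only place where the lower bound on $p$ in (H2) is used.

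\begin{lemma}[Annihilation of discrepancies]\label{lem:ann}
If the law of $(\eta_0,\xi_0)$ is homogeneous, then for all $n\ge1$ and $T>0$
\[
D(T)\le\sup_{0\le s\le T}\E|\xi_s^n-\eta_s^n|+C\,(n^\alpha/T)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\bar\chi^\pm$ be the average of $\chi^\pm_x$ over $\Lambda_n$. Then $\bar\chi^+-\bar\chi^-=\xi^n-\eta^n$, and so
\begin{equation}\label{split}
\bar\chi^++\bar\chi^-=|\xi^n-\eta^n|+2\min\{\bar\chi^+,\bar\chi^-\}\le|\xi^n-\eta^n|+2(\bar\chi^+\bar\chi^-)^{1/2}.
\end{equation}
By homogeneity and (H2), at every time,
\[
\E[\bar\chi^+\bar\chi^-]\le n^{-d}\sum_{0<|z|\le dn}\E[\chi_0^+\chi_z^-]\le Cn^\alpha\sum_zp(z)\,\E[\chi_0^+\chi_z^-].
\]
Since $D$ is nonincreasing, $D(T)$ is at most the mean of \eqref{split}, averaged over $[0,T]$. The claim follows from Jensen's inequality and \eqref{dissipation}.
\end{proof}

\subsection{Dynamics for $t\to\infty$ and the stationary states}
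Because $\alpha<d$, there are times $\ell^\alpha\ll T\ll\ell^d$ at which both lemmas are useful. We fix the exponents
\[
\sigma=\frac{d-\alpha}{\alpha+4}>0,\qquad\theta=d-2\sigma .
\]
They satisfy
\begin{equation}\label{exponents}
\theta-d=(1+\sigma)\alpha-\theta=-2\sigma ,
\end{equation}
and in particular $\theta\ge\alpha+2\sigma>0$.

\begin{theorem}[$L^1$-distance between consecutive scales]\label{thm:twoblock}
Assume {\rm(H2)} and $\beta\le\beta_0$. For every homogeneous initial law, every $\ell\ge1$ and every $t\ge\ell^\theta$,
\[
\E\big|\eta_t^\ell-\eta_t^{2\ell}\big|\le C\ell^{-\sigma}.
\]
\end{theorem}
\begin{proof}
Put $T=\ell^\theta$. The law of $\eta_{t-T}$ is homogeneous, so by the Markov property we may assume $t=T$. Fix $z\in\{0,\ell\}^d$ and couple $\eta_s$ with the process $\xi_s$ that starts from $\xi_0=\tau_z\eta_0$. The joint law is homogeneous.

Given $\eta_0$, the configurations $\xi_s$ and $\tau_z\eta_s$ have the same law. In particular, their block densities have the same conditional mean. We apply \eqref{condvar} to each of them and use \eqref{exponents}. For all $s\le T$ and $n\ge\ell$ this gives
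\begin{equation}\label{shift}
\E\big|\xi_s^n-(\tau_z\eta_s)^n\big|\le C(Tn^{-d})^{1/2}\le C\ell^{-\sigma}.
\end{equation}

We first use \eqref{shift} on the larger scale $n=\lceil\ell^{1+\sigma}\rceil$. There the shift is negligible, because
\[
|(\tau_z\eta)^n-\eta^n|\le|z|/n\le d\,\ell^{-\sigma}\qquad\text{for all }\eta\in X.
\]
Thus $\E|\xi^n_s-\eta^n_s|\le C\ell^{-\sigma}$ for $s\le T$. By \eqref{exponents} we also have $n^\alpha/T\le C\ell^{-2\sigma}$. Lemma \ref{lem:ann} yields $D(T)\le C\ell^{-\sigma}$.

Now we use \eqref{shift} with $n=\ell$ and obtain
\[
\E\big|\eta_T^\ell-(\tau_z\eta_T)^\ell\big|\le D(T)+\E\big|\xi_T^\ell-(\tau_z\eta_T)^\ell\big|\le C\ell^{-\sigma}.
\]
The theorem follows, since $\eta^{2\ell}$ is the average of $(\tau_z\eta)^\ell$ over $z\in\{0,\ell\}^d$.
\end{proof}

At time $t$, Theorem \ref{thm:twoblock} controls the scales below $t^{1/\theta}$. For product initial data, Lemma \ref{lem:var} controls the scales above it. Together they prove statement (a).

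\begin{theorem}[The high-temperature phase]\label{thm:main}
Assume {\rm(H2)} and $\beta\le\beta_0$. For every $\rho\in[0,1]$ there is exactly one ergodic stationary measure $\mu_\rho$ with density $\rho$. The homogeneous stationary measures are precisely the mixtures of the $\mu_\rho$. Moreover, for all $\ell\ge1$, $t>0$ and $f\in\cD$,
\begin{align}
\int|\eta^\ell-\rho|\dd\mu_\rho&\le C\ell^{-\sigma},\label{lln}\\
|\nu_\rho P_t(f)-\mu_\rho(f)|&\le C\,\tn f\,t^{-\sigma/\theta}.\label{relax}
\end{align}
\end{theorem}
\begin{proof}
Let $\eta_0$ have law $\nu_\rho$ and let $t\ge\ell^\theta$. Choose the largest $n=2^i\ell$, $i\ge0$, with $n^\theta\le t$. Then $t<(2n)^\theta$, and Lemma \ref{lem:var} gives $\E|\eta_t^n-\rho|\le Cn^{-\sigma}$. We add the estimates of Theorem \ref{thm:twoblock} for the scales $\ell,2\ell,\dots,n/2$ and get
\begin{equation}\label{uniform}
\E|\eta_t^\ell-\rho|\le C\ell^{-\sigma}\qquad\text{for all }t\ge\ell^\theta.
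\end{equation}

Let $\mu_\rho$ be a limit point of $T^{-1}\int_0^T\nu_\rho P_t\dd t$ as $T\to\infty$. It is homogeneous and stationary, and \eqref{uniform} implies \eqref{lln}. Hence $\varrho=\rho$ almost surely. Ergodicity, uniqueness and the description of all homogeneous stationary measures follow from Theorem \ref{thm:unique}.

For \eqref{relax} we may assume $t\ge2$. Start the coupling from $\nu_\rho\otimes\mu_\rho$ and put $n=\lfloor(t/2)^{1/\theta}\rfloor$. By \eqref{uniform} and \eqref{lln} we have $\E|\xi_s^n-\eta_s^n|\le Cn^{-\sigma}$ for $s\ge t/2$. Lemma \ref{lem:ann}, applied on the time interval $[t/2,t]$, gives
\[
D(t)\le Cn^{-\sigma}+Cn^{(\alpha-\theta)/2}\le Ct^{-\sigma/\theta}.
\]
The left side of \eqref{relax} is at most $\tn f\,D(t)$.
\end{proof}

\subsection{Dynamics at $t=\mathcal O(N)$ and the Euler limit}
We now assume in addition that $\sum_z|z|p(z)<\infty$. This is the case for $p(z)=|z|^{-d-\alpha}$ with $1<\alpha<d$. By Theorem \ref{thm:main} the flux
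\begin{equation}\label{flux}
j(\rho)=\int J\dd\mu_\rho
\end{equation}
is defined on all of $[0,1]$. The components of $J$ belong to $\cD$. The ordered coupling from Theorem \ref{thm:unique} therefore gives $|j(\rho)-j(\rho')|\le C|\rho-\rho'|$.

\begin{theorem}[Euler limit for all times]\label{thm:euler}
Assume {\rm(H2)}, $\beta\le\beta_0$ and $\sum_z|z|p(z)<\infty$. Let $u_0:\R^d\to[0,1]$ be measurable. For $N\ge1$ let the variables $\eta_0(x)$ be independent, with means equal to the averages of $u_0$ over the cubes $N^{-1}(x+[0,1)^d)$. Then, for all $t\ge0$ and $\varphi\in C_c^1(\R^d)$,
\[
\lim_{N\to\infty}\E\Big|N^{-d}\sum_x\varphi(x/N)\,\eta_{Nt}(x)-\int_{\R^d}\varphi(v)\,u(t,v)\dd v\Big|=0,
\]
where $u$ is the entropy solution of \eqref{claw} with the flux \eqref{flux}.
\end{theorem}
\begin{proof}
\textbf{Step 1:} (Local limits)\\
Fix a rational $\lambda\in[0,1]$. Let $\xi_0$ have law $\nu_\lambda$, coupled to $\eta_0$ so that $\E\chi_x(0)=|\E\eta_0(x)-\lambda|$. Define a measure $\mathcal M^N$ on $[0,\infty)\times\R^d\times X^2$ by
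\[
\mathcal M^N(\psi\otimes f)=\int_0^\infty N^{-d}\sum_x\psi(t,x/N)\,\E f(\tau_x\eta_{Nt},\tau_x\xi_{Nt})\dd t .
\]
Every subsequence has a further subsequence along which, for all rational $\lambda$, these measures converge vaguely. The limits have the form ${\rm d}t\dd v\,M_{t,v}({\rm d}\eta,{\rm d}\xi)$.

Let $f$ be local and let $\psi$ be smooth with compact support. Summation and integration by parts show that $\mathcal M^N(\psi\otimes(f\circ\tau_z-f))$ and $\mathcal M^N(\psi\otimes\bar Lf)$ are $\mathcal O(1/N)$. Hence $M_{t,v}$ is homogeneous and stationary for almost every $(t,v)$. By \eqref{relax} its second marginal is $\mu_\lambda$. Its first marginal does not depend on $\lambda$. By Theorem \ref{thm:main} it equals $\int\mu_\rho\,Y_{t,v}({\rm d}\rho)$, where $Y_{t,v}$ is the law of $\varrho(\eta)$.

By Lemma \ref{lem:order} we have $\eta\le\xi$ on $\{\varrho(\eta)\le\lambda\}$ and $\xi\le\eta$ on the complement. Both events are translation invariant and $\mu_\lambda$ is ergodic. Conditioning on either event therefore preserves homogeneity and the law of $\xi$. Lemma \ref{lem:coupling}(iii), applied to the two conditioned measures, gives
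\begin{equation}\label{identify}
\int\chi_0\dd M_{t,v}=\langle Y_{t,v},|\rho-\lambda|\rangle,\qquad\int Q\dd M_{t,v}=\langle Y_{t,v},q(\rho,\lambda)\rangle .
\end{equation}

\noindent\textbf{Step 2:} (Entropy inequality)\\
Let $\psi\ge0$ be as in \eqref{entropy}. Write $\psi_x=\psi(t,x/N)$ and $m=m^++m^-$. We test \eqref{balance} with $\psi$ and drop the terms $A_x^\pm\ge0$. With the process evaluated at time $Nt$, this gives
\[
N^{-d}\sum_x\psi(0,x/N)\,\E\chi_x(0)+\int_0^\infty N^{-d}\sum_x\E\Big[\chi_x\,\partial_t\psi_x+\sum_zN(\psi_{x+z}-\psi_x)\,m(x,x+z)\Big]\dd t\ge0 .
\]
The quantity $N^{-d}\sum_x|N(\psi_{x+z}-\psi_x)-z\cdot\nabla\psi(t,x/N)|$ tends to zero for each $z$. By telescoping along a lattice path it is at most $C|z|$. Since $\sum_z|z|B(z)<\infty$, dominated convergence allows us to replace the inner sum by $\nabla\psi(t,x/N)\cdot(Q\circ\tau_x)$.

We pass to the limit and use \eqref{identify}. This proves \eqref{entropy} for rational $\lambda$, and by continuity for all $\lambda$. Theorem \ref{thm:diperna} shows that $Y_{t,v}=\delta_{u(t,v)}$, independently of the subsequence. So the first marginal of $M_{t,v}$ is $\mu_{u(t,v)}$.

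\noindent\textbf{Step 3:} (Conclusion)\\
Put $S_N(t)=N^{-d}\sum_x\varphi(x/N)\eta_{Nt}(x)$ and $S(t)=\int\varphi\,u(t,\cdot)\dd v$. Replacing $\eta_{Nt}(x)$ by $(\tau_x\eta_{Nt})^\ell$ changes $S_N$ by $\mathcal O(\ell/N)$. For any continuous function $w(t,v)$, Step 2 and \eqref{lln} then imply
\[
\limsup_{N\to\infty}\int_0^T\E|S_N(t)-S(t)|\dd t\le\int_0^T\!\!\int_{\R^d}|\varphi|\,\big(C\ell^{-\sigma}+2|u-w|\big)\dd v\dd t .
\]
The right side can be made arbitrarily small.

In Dynkin's formula for $S_N(t)-S_N(s)$, the drift is at most $C|t-s|$ and the martingale has variance at most $C|t-s|N^{-d}$. Both bounds use the first moment of $p$. Thus the functions $t\mapsto\E|S_N(t)-S(t)|$ are equicontinuous. As they tend to zero in $L^1(0,T)$ for every $T$, they do so at every $t$.
\end{proof}

\begin{remark}
For $\cE\ne0$ and small $\beta$ the flux is nonlinear. Indeed, \eqref{lln} is uniform in $\beta\le\beta_0$. Every limit point of $\mu_\rho$ as $\beta\to0$ therefore has almost sure density $\rho$ and is stationary for $\beta=0$. By Theorem \ref{thm:unique} it equals $\nu_\rho$. Hence $j(\rho)\to\rho(1-\rho)\sum_zz\,p(z)\Phi(-\cE\cdot z)$, and the last sum has a positive scalar product with $\cE$.
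\end{remark}

\section{Conclusions}
For the driven Ising lattice gas with long jumps we have established the expected high-temperature picture. There is one ergodic stationary state for each density, and it attracts the product measure of that density. If the jump kernel has a finite first moment, these states determine the flux of a conservation law which governs the gas beyond shocks. The temperature enters only through Lemma \ref{lem:coupling}, and no expansion of the stationary measures is needed.

Two questions remain open. The first is existence at every density under (H0) or (H1) alone, which requires a substitute for Lemma \ref{lem:ann}. The second is the ferromagnet with only nearest-neighbour jumps. Our $\beta_0$ tends to zero with the weight of the long jumps, so this case cannot be reached by a limit at fixed temperature.

\appendix
\section{Appendix}\label{app}
This appendix contains the construction of the coupling and the proof of Theorem \ref{thm:diperna}.
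\medskip

\noindent\textit{Proof} of Lemma \ref{lem:coupling}:

\noindent\textbf{Step 1:} (Bounds on the rates)\\
The function $\Phi$ is nonincreasing and $e^s\Phi(s)=\Phi(-s)$ is nondecreasing. So $\log\Phi$ is Lipschitz continuous with constant $1$. With $r(z)=e^{-\beta h_0}p(z)\Phi(-\cE\cdot z)$ and $\varepsilon=e^{2\beta h_0}-1$ we obtain
\begin{equation}\label{rbounds}
r(b-a)\le c(a,b,\eta)\le(1+\varepsilon)\,r(b-a).
\end{equation}

Under (H1) put $V_+(a,b)=V_-(a,b)=V(a,b)$. Under (H0) and for $|a-b|=1$, let $V_+(a,b)$ consist of the neighbours of $a$ other than $b$, and let $V_-(a,b)$ consist of the neighbours of $b$ other than $a$. For the other pairs let both sets be empty. Under (H0) we then have $\Delta(a,b,\eta)=\sum_{V_-}\eta(y)-\sum_{V_+}\eta(y)$ whenever $|a-b|=1$. In both settings,
\begin{equation}\label{witness}
c(a,b,\xi)>c(a,b,\eta)\ \Longrightarrow\
\begin{cases}\xi(y)>\eta(y)\text{ for some }y\in V_+(a,b),\ \text{ or}\\ \xi(y)<\eta(y)\text{ for some }y\in V_-(a,b).\end{cases}
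\end{equation}

We claim that for small $\beta$
\begin{equation}\label{budget}
\varepsilon\sum_{b:\,y\in V_+(a,b)}r(b-a)\le\tfrac12\,r(y-a),\qquad
\varepsilon\sum_{a:\,y\in V_-(a,b)}r(b-a)\le\tfrac12\,r(b-y).
\end{equation}
Consider the first sum, for $y\ne a$. Under (H0) it is empty unless $|y-a|=1$, and then it is at most $2d\,e^{2|\cE|}r(y-a)$. Under (H1) and for $|y-a|\le R$, it is at most $\sum_zr(z)\le Cr(y-a)$. Under (H1) and for $|y-a|>R$, only sites $b$ with $|b-y|\le R$ contribute, and each of them has $r(b-a)\le\kappa e^{R|\cE|}r(y-a)$. The second sum is treated in the same way, according to whether $|y-b|\le R$. None of these constants depends on $\beta$. So \eqref{budget} holds for $\beta\le\beta_0$ if $\beta_0\in(0,1]$ is small enough.
\medskip

\noindent\textbf{Step 2:} (The transitions)\\
Call a site \emph{full} if it is occupied in both copies, and \emph{empty} if it is vacant in both. A jump $a\to b$ is possible in both copies exactly if $a$ is full and $b$ is empty. The coupled process has three kinds of transitions.
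\begin{itemize}
\item[(T1)] If $a$ is full and $b$ is empty, both copies jump $a\to b$ at rate $\min\{c(a,b,\eta),c(a,b,\xi)\}$.
\item[(T2)] Let $a$ be full, $b$ empty and $c(a,b,\xi)>c(a,b,\eta)$. Let $y$ be the lexicographically first site provided by \eqref{witness}. At rate $c(a,b,\xi)-c(a,b,\eta)$ the copy $\xi$ jumps $a\to b$, and simultaneously $\eta$ makes a \emph{companion jump}. This is $a\to y$ if $\xi(y)>\eta(y)$, and $y\to b$ if $\xi(y)<\eta(y)$. The same rule applies with the roles of $\eta$ and $\xi$ exchanged.
\item[(T3)] A jump that is possible in only one copy is made by that copy alone. Its rate is the rate \eqref{rates}, minus the total rate at which it occurs as a companion jump.
\end{itemize}
A companion jump is possible in only one copy. It goes either from a full site to a discrepancy, or from a discrepancy to an empty site. The two inequalities in \eqref{budget} correspond to these two cases. Together with \eqref{rbounds} they show that every jump $x\to y$ in (T3) keeps a rate of at least $\frac12r(y-x)$. In particular all rates are nonnegative. In each copy every possible jump occurs at total rate \eqref{rates}, so both marginal generators are $L$.
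\medskip

\noindent\textbf{Step 3:} (Existence of the process)\\
Attach to the pair $(a,b)$ its transitions (T1) and (T2), the rates which the latter subtract in (T3), and the unreduced rates of $a\to b$ in (T3). These terms are bounded by $p(b-a)$. They depend on, and act on, only the boundedly many sites of $V(a,b)\cup\{a,b\}$. The summability condition quoted in the introduction follows. Hence the rules define a translation invariant Feller process.
\medskip

\noindent\textbf{Step 4:} (Motion of the discrepancies)\\
Transitions (T1) do not affect discrepancies. In (T2), with the companion jump $a\to y$, the site $a$ becomes empty, $y$ becomes full, and the positive discrepancy moves from $y$ to $b$. With the companion jump $y\to b$, the site $y$ becomes empty, $b$ becomes full, and the negative discrepancy moves from $y$ to $a$. If the roles of the copies are exchanged, so are the signs. A transition (T3) either exchanges a discrepancy with a full or an empty site, or it removes two discrepancies of opposite sign. No transition creates a discrepancy.

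Let $m^\pm(x,y)$ be the total rate at which a discrepancy of sign $\pm$ moves from $x$ to $y$. Let $A_x^\pm$ be the rate at which such a discrepancy is removed at $x$. Then \eqref{balance} holds. A move from $x$ to $y$ comes either from (T3) between these two sites, or from (T2) with $y\in\{a,b\}$ and $x\in V(a,b)$. So the first bound in \eqref{mA} holds with
\[
B(z)=2\Big(\sum_wp(w)\Big)\mathbf 1_{\{|z|\le R\}}+3\sum_{|w|\le R}p(z+w).
\]
This function is summable, and it has a finite first moment if $p$ has.

Let $\chi_x^+\chi^-_y=1$. The jumps $x\to y$ of $\xi$ and $y\to x$ of $\eta$ both remove this pair, and neither is a companion jump. Their total rate is at least
\[
r(y-x)+r(x-y)\ge e^{-h_0}\Phi(0)\,p(y-x).
\]
This is the second bound in \eqref{mA}. Property (ii) follows from the lower bound on the rates in (T3), after decreasing $\gamma$ if necessary.
\medskip

\noindent\textbf{Step 5:} (The currents)\\
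Let $\eta\le\xi$, so that all discrepancies are positive and none can be removed. In every transition the displacement of the $\xi$-particle minus that of the $\eta$-particle equals the displacement of the discrepancy. This is clear for (T1) and (T3). For (T2) it reads $(b-a)-(y-a)=b-y$ if $\xi$ has the larger rate, and $(b-y)-(b-a)=a-y$ if $\eta$ has.

Group the transitions into classes modulo translations. Under a homogeneous measure $M$, all members of a class have the same mean rate. The integrals of $J(\xi)$, $J(\eta)$ and $Q$ are the sums, over all classes, of this mean rate times the respective displacement. Indeed, each current counts the one member of the class in which the respective object leaves the origin. The sums converge absolutely because $p$ has a finite first moment. This proves the first identity in (iii), and the second follows by symmetry.\qed
\bigskip

\noindent\textit{Proof} of Theorem \ref{thm:diperna}:

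\noindent\textbf{Step 1:} (Initial values)\\
Let $\zeta\in C_c^\infty(\R^d)$ be nonnegative. We use \eqref{entropy} with $\zeta$ times a cut-off function in time. For almost every $t$ this gives
\[
\int\zeta\,\langle Y_{t,v},|\rho-\lambda|\rangle\dd v\le\int\zeta\,|u_0-\lambda|\dd v+C_\zeta t .
\]
Let $K\subset\R^d$ be compact and $\delta>0$. Approximate $u_0$ in $L^1_{\rm loc}$ by a continuous function and take a fine partition of unity. This yields finitely many $\zeta_i\ge0$ and $\lambda_i\in[0,1]$ with $\sum_i\zeta_i=1$ on $K$ and $\sum_i\int\zeta_i|u_0-\lambda_i|\dd v\le\delta$. By the triangle inequality,
\[
\int_K\langle Y_{t,v},|\rho-u_0(v)|\rangle\dd v\le2\delta+t\sum_iC_{\zeta_i}
\]
for almost every $t$. Hence the left side has essential limit zero as $t\to0$.
\medskip

\noindent\textbf{Step 2:} (Doubling of the variables)\\
Let $Y$ and $Y'$ be measure-valued entropy solutions. Put
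\[
W=\langle Y_{t,v}\otimes Y'_{t,v},|\rho-\rho'|\rangle,\qquad Z=\langle Y_{t,v}\otimes Y'_{t,v},q(\rho,\rho')\rangle .
\]
Take $\psi\ge0$ with compact support in $(0,\infty)\times\R^d$, a mollifier $\omega_\delta$, and the test function
\[
\psi\big(\tfrac{t+t'}2,\tfrac{v+v'}2\big)\,\omega_\delta(t-t',v-v').
\]
Write \eqref{entropy} for $Y$ with $\lambda=\rho'$ and integrate against $Y'_{t',v'}({\rm d}\rho')\dd t'\dd v'$. Add the same inequality with the roles of $Y$ and $Y'$ exchanged. Since $|\rho-\rho'|$ and $q$ are symmetric, the derivatives of $\omega_\delta$ cancel.

Both functions are continuous, so they are uniform limits of finite sums of products $f(\rho)g(\rho')$. Continuity of translations in $L^1_{\rm loc}$ therefore allows the limit $\delta\to0$. We obtain $\partial_tW+\operatorname{div}Z\le0$ in the sense of distributions on $(0,\infty)\times\R^d$.

We have $0\le W\le1$ and $|Z|\le\operatorname{Lip}(j)\,W$. Hence $t\mapsto e^{-\operatorname{Lip}(j)t}\int e^{-|v|}W(t,v)\dd v$ is essentially nonincreasing. By Step 1 its essential limit at $t=0$ is zero. Thus $W=0$ almost everywhere, which means that $Y_{t,v}$ and $Y'_{t,v}$ are the same point mass.\qed

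\end{document}
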